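\documentclass[11pt, a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\ov}{\overline}
\newcommand{\br}[1]{\langle #1 \rangle}

\begin{document}

\title{Torsion primes and divisors of small degree on modular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that an elliptic curve over a number field of degree $d$ has a rational point of prime order $p$. It is expected that $p\leq 3d+1$ when $p$ is large. We prove that if this fails, then $\gg p^{1/3}/\log p$ newforms of weight $2$ and level $p$ have a central zero that is not forced by the functional equation. Thus the sharp bound follows from a rank estimate that allows polynomially many exceptions; we do not prove such an estimate. We also show, with no hypothesis, that on a modular curve of odd level and index $\mu$ the N\'eron--Tate height of a sum of at most $\mu/120$ distinct points is comparable to the sum of the heights of their $j$-invariants, up to a bounded error.
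\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}
Let $N$ be a positive integer, and let $J_0(N)$ and $J_1(N)$ be the Jacobians of the modular curves $X_0(N)$ and $X_1(N)$ over $\Q$. A divisor of degree $0$ supported on the cusps has a torsion class, by the theorem of Manin and Drinfeld. Yoo \cite{Yoo} found the structure of the group formed by the classes of the rational cuspidal divisors on $X_0(N)$. Najman, Nie, Wei, Zhu and Zou \cite{NNWZZ} have recently shown that this group is all of $J_0(N)(\Q)_{\mathrm{tors}}$, and likewise for $J_1(N)$. For $J_0(N)$ with $N$ prime, this is a theorem of Mazur \cite{Maz77}.

These groups were first studied in order to find the points of small degree on modular curves. The basic result in that direction is the following; see \cite{Mer96}, the appendix of \cite{DKSS}, and \cite{Yap} for a recent proof of boundedness.

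\begin{theorem}[Merel, Oesterl\'e]
If an elliptic curve over a number field of degree $d$ has a rational point of prime order $p$, then $p\leq (3^{d/2}+1)^2$.
\end{theorem}

For every prime $p\equiv 1 \pmod 3$, there is a curve with $j=0$ having a point of order $p$ over a field of degree $(p-1)/3$ \cite{CCS}. These examples are believed to be extremal.

\begin{conjecture}\label{conj:main}
For every sufficiently large prime $p$, each non-cuspidal point of $X_1(p)$ has degree at least $(p-1)/3$.
\end{conjecture}

The work closest to ours is the following.
\begin{enumerate}
\item Derickx, Kamienny, Stein and Stoll \cite{DKSS} found all torsion primes in degrees $4$ to $7$. One of their tools is to kill the class of a point by a Hecke operator and to compare the resulting function with the gonality.
\item Derickx and Stoll \cite{DS} deduced the bound $p\leq 3d+1$ for large $d$ from conjectures saying that newforms of prime level with unexpectedly high analytic rank are very sparse.
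\end{enumerate}
With the torsion subgroup known, the difficulty lies in the classes of infinite order. In this paper we show that the class of a non-cuspidal divisor of small degree is large in two senses: it does not lie in a small abelian subvariety, and its height is not small.

\subsection{Main results}
Let $p\geq 5$ be a prime, let $w$ be the Atkin--Lehner involution of $X_0(p)$, and let $a$ be a generator of $\Delta:=(\Z/p\Z)^\times/\{\pm1\}$. We put
\[
B_0:=(1-w)J_0(p) \quad\text{and}\quad B_1:=(1-\br a)J_1(p).
\]
For $i=0,1$, let $A_i$ be the identity component of the Zariski closure of $B_i(\Q)$, and let
\[
r_i=r_i(p):=\dim A_i \quad\text{and}\quad \lambda_i:=\lceil 40(r_i+1)\log(r_i+2)\rceil.
\]
By the theorems of Kolyvagin--Logachev \cite{KL} and Kato \cite[Cor. 14.3]{Kato}, the abelian variety attached to a newform $f$ of weight $2$ has finitely many rational points if $L(f,1)\neq 0$. So $r_0$ is at most the number of newforms for $\Gamma_0(p)$ with root number $+1$ and $L(f,1)=0$, and $r_1$ is at most the number of newforms for $\Gamma_1(p)$ with non-trivial character and $L(f,1)=0$. We say that a newform of either kind has an \emph{unforced zero}.

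\begin{theorem}\label{thm:torsion}
Let $p\geq 5$ be a prime. Suppose that an elliptic curve over a number field of degree $d$ has a rational point of order $p$, and that $p>3d+1$. Then
\[
p<1830\cdot\min\left(d\lambda_0^2,\ d\lambda_1,\ \lambda_0^2\lambda_1\right).
\]
\end{theorem}

The last entry of the minimum does not involve $d$. Since $r_i\leq p^2$, we have $\lambda_i\ll (r_i+1)\log p$, and the following is immediate.

\begin{corollary}\label{cor:zeros}
There is an absolute constant $c>0$ with the following property. If
\[
(r_0+1)^2(r_1+1)\leq \frac{cp}{(\log p)^3},
\]
then every non-cuspidal point of $X_1(p)$ has degree at least $(p-1)/3$. In particular, if $p$ is large and $X_1(p)$ has a non-cuspidal point of smaller degree, then $\gg p^{1/3}/\log p$ newforms of level $p$ have an unforced zero.
\end{corollary}

Theorem \ref{thm:torsion} also shows that either one of the estimates $r_0\leq p^{o(1)}$ and $r_1\leq p^{o(1)}$ would give $p\leq d^{1+o(1)}$. There is a companion result for isogenies.

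\begin{theorem}\label{thm:isogeny}
Let $p\geq 5$ be a prime. Every non-cuspidal closed point of $X_0(p)$ of degree at most $p/(915\lambda_0^2)$ is stable under $w$. In particular, if a non-CM elliptic curve over a number field of odd degree $d$ has a rational $p$-isogeny, then $p<915\,d\lambda_0^2$.
\end{theorem}

Our second main result does not involve ranks. Let $h$ be the absolute logarithmic Weil height, and let $\widehat h$ be the N\'eron--Tate height attached to a symmetric theta divisor on a Jacobian.

\begin{theorem}\label{thm:height}
Let $\Gamma$ be a congruence subgroup of $\mathrm{PSL}_2(\Z)$ of level $N$ and index $\mu$. Let $\ell$ be a prime not dividing $N$, and let $1\leq d\leq \mu/(60\ell)$. Then there is a constant $C(\Gamma)$ such that
\[
\frac1{850}\sum_{i=1}^d h(j(x_i))-C(\Gamma)\ \leq\ \widehat h\left(x_1+\dots+x_d-d\cdot\infty\right)\ \leq\ \frac1{10}\sum_{i=1}^d h(j(x_i))+C(\Gamma)
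\]
for all distinct non-cuspidal points $x_1,\dots,x_d\in X_\Gamma(\ov\Q)$. The lower bound also holds when the points are not distinct.
\end{theorem}

The fibres of $j$ have degree $\mu$ and are all linearly equivalent. So for odd $N$ the range of $d$ is optimal up to a constant factor. The lower bound strengthens the linear gonality bounds of Ogg \cite{Ogg} and Abramovich \cite{Abr}, which say only that a divisor of small degree does not move in a pencil. It comes from the following inequality, where $\theta$ and $\xi$ are the two standard divisor classes on a power of a curve (see Section \ref{sec:notation}).

\begin{theorem}\label{thm:nef}
Let $X$ be a smooth projective geometrically connected curve of genus $g$ over $\F_q$, and let $R=\#X(\F_q)$. If $R>(q+1)d$, then the class
\[
\theta-\frac{(R-(q+1)d)^2}{4q(g+d-1)}\cdot\xi
\]
is nef on $X^d$.
\end{theorem}

For $d=1$ this is Weil's upper bound for $R$. As a by-product, we obtain the order of magnitude of one boundary of the nef cone of the $d$-th symmetric power of a general curve, for all $d$ up to a fixed multiple of the genus (Corollary \ref{cor:general}).

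\begin{remark}
These results fall short of Conjecture \ref{conj:main}, and of an unconditional bound $p\ll_\epsilon d^{1+\epsilon}$. The known non-vanishing theorems give only $r_0\ll p$ and $r_1\ll p^2$, which is not enough in Theorem \ref{thm:torsion}. Also, our proof of Theorem \ref{thm:height} gives no useful estimate for $C(\Gamma)$ in terms of $N$.
\end{remark}

\subsection{Outline of the proofs}
\mbox{}

\smallskip
\noindent\textbf{Step 1}: A non-zero rational divisor that avoids the cusps and has a torsion class must be large (Section \ref{sec:torsion classes}). This use of the gonality and the Eichler--Shimura relation is taken from \cite{DKSS, DS}.

\smallskip
\noindent\textbf{Step 2}: We look for a Hecke operator of small degree that kills $A_i$ (Section \ref{sec:span}). The characteristic polynomial of $T_2$ on $A_i$ gives one of degree exponential in $r_i$. Using many operators at once and the box principle, we find one of degree polynomial in $r_i$. It follows that a point of small degree is stable under $w$ on $X_0(p)$, and under a large group of diamond operators on $X_1(p)$.

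\smallskip
\noindent\textbf{Step 3}: Stability under $w$ forces ramification at $p$, and this gives the sharp bound $p\leq 3d+1$ (Section \ref{sec:proof}).

\smallskip
\noindent\textbf{Step 4}: For the heights, we reduce a family of divisors modulo $\ell$ and pair it with a suitable Frobenius twist of itself (Section \ref{sec:heights}). The two meet at every supersingular point, and the Hodge index theorem turns this into a lower bound. The argument combines the proof of the Riemann hypothesis for curves with Ogg's count of supersingular points \cite{Ogg}. The way we bound the cross terms goes back to Mumford \cite{Mum}.

\subsection{Notation and convention}\label{sec:notation}
In Sections \ref{sec:torsion classes}--\ref{sec:proof}, $p\geq5$ is a prime and $X$ is $X_0(p)$ or $X_1(p)$. We use the model of $X_1(p)$ that classifies pairs $(E,P)$ with $P$ a point of order $p$.
\begin{itemize}
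\item[--] $Y$ : the complement of the cusps in $X$.
\item[--] $\mu$ : the degree of $j$ on $X$, namely $p+1$ for $X_0(p)$ and $(p^2-1)/2$ for $X_1(p)$.
\item[--] $\mathrm{Div}(Y)$ : the free abelian group on $Y(\ov\Q)$. A divisor is \emph{rational} if it is Galois invariant, and a closed point is identified with the sum of its geometric points.
\item[--] $\|Z\|$ : the sum of the absolute values of the coefficients of a divisor $Z$.
\item[--] $\br b(E,P):=(E,bP)$ for $b\in\Delta$. These operators act trivially on $X_0(p)$.
\item[--] $T_n(E,P):=\sum_C(E/C,P+C)$ for $p\nmid n$, where $C$ runs over the $\sigma(n)$ subgroups of order $n$, and similarly on $X_0(p)$. Thus $\|T_nZ\|\leq\sigma(n)\|Z\|$.
\item[--] $M_n:=T_{q_1}\cdots T_{q_k}$ if $n=q_1\cdots q_k$ with primes $q_i\neq p$, not necessarily distinct.
\end{itemize}
In Section \ref{sec:heights}, $X$ is any smooth projective curve of genus $g\geq1$, and we use the following numerical classes on $X^d$.
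\begin{itemize}
\item[--] $\xi$ : the sum of the pull-backs of a point under the $d$ projections. It is ample.
\item[--] $\theta$ : the pull-back of a theta divisor under the sum map from $X^d$ to the Jacobian.
\item[--] $\Delta_{ik}$ : the diagonal $\{x_i=x_k\}$.
\end{itemize}

\section{Torsion classes of small degree}\label{sec:torsion classes}
In this section, we prove that Hecke operators do not kill non-cuspidal divisors, and we deduce a converse to the theorem of Manin and Drinfeld for divisors of small degree.

\begin{lemma}\label{lem:injective}
Let $Q=bM_n+\sum_{n'<n}b_{n'}M_{n'}$, where $b$ is a non-zero integer, $b_{n'}\in\Z[\Delta]$, and all indices are prime to $p$. Then $Q$ is injective on $\mathrm{Div}(Y)$.
\end{lemma}
\begin{proof}
We attach a positive integer $c(E)$ to each elliptic curve $E$ over $\ov\Q$. If $E$ has CM, then $c(E)$ is the conductor of $\mathrm{End}(E)$. In each isogeny class without CM we fix a curve $E_0$, and $c(E)$ is the degree of the cyclic isogeny $E_0\to E$. For a prime $q$, the graph of $q$-isogenies has the following standard properties (see \cite[Sec. 4.2]{Koh} for the CM case).
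\begin{enumerate}
\item We have $c(E/C)\leq q\,c(E)$ for every subgroup $C$ of order $q$, with equality for at least one $C$.
\item If $q$ divides $c(E')$, then exactly one subgroup $C'\subset E'$ of order $q$ satisfies $c(E'/C')=c(E')/q$.
\end{enumerate}
For $z\in Y(\ov\Q)$, let $c(z)$ be the invariant of the underlying curve. For $q\neq p$, call $z'$ a \emph{$q$-child} of $z$ if $z'$ occurs in $T_qz$ and $c(z')=q\,c(z)$. Every point has a $q$-child by (1). A point $(E',P')$ is a $q$-child of at most one point. Indeed, by (2) and the dual isogeny, that point must be $(E'/C',\,q^{-1}P'+C')$. The same holds on $X_0(p)$.

Now let $Z\neq0$, and choose $z_0$ in its support with $c(z_0)$ maximal. Write $n=q_1\cdots q_k$, and for each $i$ choose a $q_i$-child $z_i$ of $z_{i-1}$. Then $c(z_k)=n\,c(z_0)$. So by (1), the point $z_k$ does not occur in $b_{n'}M_{n'}Z$ for $n'<n$. Consider a chain that starts in the support of $Z$ and reaches $z_k$ through $T_{q_1},\dots,T_{q_k}$. It must give equality in (1) at each step, so it is the chain $z_0,\dots,z_k$. Hence the coefficient of $z_k$ in $QZ$ is a positive multiple of $b$ times the coefficient of $z_0$ in $Z$, and $QZ\neq0$.
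\end{proof}

\begin{proposition}\label{prop:torsion class}
Let $Z\in\mathrm{Div}(Y)$ be a non-zero rational divisor of degree $0$ whose class is torsion. Then
\[
\mu\leq\frac{3200}{7}\,\|Z\|.
\]
\end{proposition}
\begin{proof}
Let $J$ be the Jacobian of $X$ and let $\eta:=T_3-1-3\br3$. By the Eichler--Shimura relation \cite[Th. 8.7.2]{DiSh}, $\eta$ kills $J(\F_3)$. Reduction modulo $3$ is injective on $J(\Q)_{\mathrm{tors}}$ \cite[Appendix]{Katz}, so $\eta$ kills $J(\Q)_{\mathrm{tors}}$. Thus $\eta Z$ is principal.

By Lemma \ref{lem:injective}, we have $\eta Z\neq0$. So $X$ has a non-constant function of degree $\frac12\|\eta Z\|\leq4\|Z\|$. The gonality of $X$ over $\C$ is at least $7\mu/800$ \cite[Th. 0.1]{Abr}, and the result follows.
\end{proof}

\section{Small annihilators of the Mordell--Weil group}\label{sec:span}
In this section, we construct operators of small degree that kill $A_0$ and $A_1$, and we prove Theorem \ref{thm:isogeny}.

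\begin{lemma}\label{lem:box}
Let $A$ be a complex abelian variety of dimension $r$, and let $\lambda=\lceil40(r+1)\log(r+2)\rceil$. Let $t_1,\dots,t_\lambda$ be endomorphisms of $A$ that are simultaneously diagonalizable on $\mathrm{Lie}(A)$, with eigenvalues of absolute value at most $2\lambda$. Then $\sum c_it_i=0$ for some $c_i\in\{0,1,-1\}$, not all zero.
\end{lemma}
\begin{proof}
We may assume that $r\geq1$. Fix a common eigenbasis. For a subset $I$ of $\{1,\dots,\lambda\}$, the vector of eigenvalues of $\sum_{i\in I}t_i$ lies in the cube $[-2\lambda^2,2\lambda^2]^{2r}\subset\C^r$. This cube is a union of $(8\lambda^2)^{2r}$ cubes of side $1/2$. Since $\lambda\leq42(r+2)^2$, we have
\[
2r\log_2(8\lambda^2)\leq r\left(28+11.6\log(r+2)\right)\leq40r\log(r+2)<\lambda.
\]
Hence two different subsets give vectors in the same small cube.

Let $t=\sum c_it_i$ be the difference of the two sums. Its eigenvalues on $\mathrm{Lie}(A)$ have absolute value less than $1$. Together with their complex conjugates, they are the roots of the characteristic polynomial of $t$ on $H_1(A,\Z)$. The product of the non-zero roots of a monic integral polynomial is a non-zero integer, so all the roots vanish. As $t$ is diagonalizable, we get $t=0$.
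\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:isogeny}]
Let $D$ be a non-cuspidal closed point of $X_0(p)$ of degree $d$ with $wD\neq D$. We must show that $p<915\,d\lambda_0^2$, and so we may assume that $\lambda_0<p$.

The operators $T_1,\dots,T_{\lambda_0}$ are defined over $\Q$ and commute with $w$, so they preserve $A_0$. They are simultaneously diagonalizable, and the eigenvalues of $T_n$ have absolute value at most $\tau(n)\sqrt n\leq2n$, where $\tau(n)$ is the number of divisors of $n$. By Lemma \ref{lem:box}, some operator
\[
Q=\sum_{n\leq\lambda_0}c_nT_n,\qquad c_n\in\{0,1,-1\}\text{ not all zero},
\]
kills $A_0$. Put $Z:=Q(1-w)D$. By the Hecke relations, $T_n-M_n$ is an integral combination of the $M_{n'}$ with $n'<n$. So $Z\neq0$ by Lemma \ref{lem:injective}.

Next, we have
\[
(1-w)D=(1-w)(D-d\cdot\infty)+d\cdot((\infty)-(0)).
\]
The class of the first term lies in $B_0(\Q)$, so a non-zero multiple of it lies in $A_0$. The class of the second term is torsion. Therefore the class of $Z$ is torsion. Finally, $\sum_{n\leq\lambda}\sigma(n)=\sum_{k\leq\lambda}k\lfloor\lambda/k\rfloor\leq\lambda^2$, and so $\|Z\|\leq2d\lambda_0^2$. By Proposition \ref{prop:torsion class}, we obtain
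\[
p+1\leq\frac{6400}{7}\,d\lambda_0^2<915\,d\lambda_0^2.
\]

For the last assertion, note that a $p$-isogeny over a field of odd degree gives a closed point of odd degree. If $w$ preserves it, then $w$ fixes one of its geometric points. The corresponding curve has an endomorphism of degree $p$, so it has CM.
\end{proof}

\begin{proposition}\label{prop:diamond}
Let $D$ be a non-cuspidal closed point of $X_1(p)$ of degree $d$, and let $m$ be the index of its stabilizer in $\Delta$. Then $m\leq\lambda_1$ or $p^2-1<1830\,d\lambda_1$.
\end{proposition}
\begin{proof}
Suppose that $m>\lambda_1$. We apply Lemma \ref{lem:box} to the operators $\br a^i$ on $A_1$ for $0\leq i<\lambda_1$. This gives a non-zero polynomial $Q$ of degree less than $\lambda_1$, with coefficients in $\{0,1,-1\}$, such that $Q(\br a)$ kills $A_1$. Put
\[
Z:=Q(\br a)(1-\br a)D.
\]
The closed points $\br a^iD$ for $0\leq i\leq\lambda_1$ are distinct, so $Z\neq0$. Also, $\|Z\|\leq2d\lambda_1$.

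Let $c$ be a rational cusp of $X_1(p)$. The class of $(1-\br a)(D-d\cdot c)$ lies in $B_1(\Q)$, and the class of $(1-\br a)c$ is torsion. So the class of $Z$ is torsion as before. Proposition \ref{prop:torsion class} now gives $(p^2-1)/2<915\,d\lambda_1$.
\end{proof}

\section{Torsion primes}\label{sec:proof}
In this section, we prove Theorem \ref{thm:torsion}. We begin with a local argument. The invariant $\delta$ below is the degree of a finite flat group scheme in the sense of Fargues \cite{Far}. Similar ramification estimates appear in the work of Lozano-Robledo \cite{LR}.

\begin{lemma}\label{lem:local}
Let $D$ be a non-cuspidal closed point of $X_1(p)$ of degree $d$. If its image in $X_0(p)$ is stable under $w$, then $p\leq3d+1$.
\end{lemma}
\begin{proof}
Let $v$ be the valuation of $\ov\Q_p$ with $v(p)=1$, and let $z=(E,C)\in Y_0(p)(\ov\Q_p)$. Choose a finite extension of $\Q_p$ over which $z$ is defined and $E$ is semistable. The isogeny $\phi:E\to E/C$ induces a power series $\phi(t)$ on the formal groups of the N\'eron models. We put $\delta(z):=v(\phi'(0))$. By semistability, this does not depend on the extension. The composite of $\phi$ and its dual is multiplication by $p$, so
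\begin{equation}\label{eq:delta w}
\delta(z)+\delta(wz)=1.
\end{equation}
The formal group has finite height, so $\phi(t)$ has finite Weierstrass degree. Its zeros in the open unit disc are simple, and they are the parameters of the points of $C$ that lie in the formal group. Let $P$ generate $C$. By the Weierstrass preparation theorem,
\begin{equation}\label{eq:delta}
\delta(z)=\begin{cases}(p-1)\,v(t(P))&\text{if $P$ lies in the formal group,}\\0&\text{otherwise.}\end{cases}
\end{equation}

Now let $K$ be the residue field of $D$. Since $p\geq5$, the point $D$ is given by a pair $(E,P)$ over $K$. Each of the $d$ embeddings $\iota:K\to\ov\Q_p$ gives a point $z_\iota\in Y_0(p)(\ov\Q_p)$, and every geometric point of the image of $D$ arises equally often. By the hypothesis and (\ref{eq:delta w}), we have
\[
\sum_\iota\delta(z_\iota)=\frac d2.
\]
In particular, $\delta(z_\iota)>0$ for some $\iota$. Let $\mathfrak p$ be the corresponding prime of $K$, and let $e$ be its ramification index. As $p\geq5$, the curve $E$ becomes semistable over an extension of $K_{\mathfrak p}$ of degree at most $6$. The parameter $t(P)$ lies in the maximal ideal of this extension. Hence $\delta(z_\iota)\geq(p-1)/(6e)$ by (\ref{eq:delta}). At least $e$ embeddings induce $\mathfrak p$, and they all give the same value of $\delta$. Therefore $d/2\geq(p-1)/6$.
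\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torsion}]
The given point defines a closed point $D$ of $X_1(p)$ of degree at most $d$. Decreasing $d$ preserves the hypothesis and strengthens the conclusion, so we may assume that $D$ has degree $d$. Let $D_0$ be its image in $X_0(p)$, of degree $d_0\leq d$. By Lemma \ref{lem:local}, $D_0$ is not stable under $w$. So Theorem \ref{thm:isogeny} gives
\begin{equation}\label{eq:d0}
p<915\,d_0\lambda_0^2,
\end{equation}
which implies the first of the three inequalities.

Let $H\subset\Delta$ be the stabilizer of $D$, and let $m$ be its index. Suppose first that $m>\lambda_1$. By Proposition \ref{prop:diamond}, we have $p^2-1<1830\,d\lambda_1$, which implies the second inequality. Since $3d<p-1$, it also gives $p+1<610\,\lambda_1$, and hence the third.

Suppose next that $m\leq\lambda_1$. The stabilizer in $\Delta$ of a geometric point $(E,P)$ is a subquotient of $\mathrm{Aut}(E)/\{\pm1\}$, so it has order at most $3$. Thus at least $\#H/3$ geometric points of $D$ lie above each geometric point of $D_0$. Since $\#H=(p-1)/(2m)$, we get
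\[
1\leq d_0\leq\frac{6dm}{p-1}<2\lambda_1.
\]
This gives $p\leq6d\lambda_1+1$, and hence the second inequality. The third follows from $d_0<2\lambda_1$ and (\ref{eq:d0}).
\end{proof}

\begin{remark}
The hypothesis on $r_0$ can be replaced by one of Maeda type. A positive proportion of the newforms for $\Gamma_0(p)$ have $L(f,1)\neq0$ \cite{IS}. So if $p$ is large and $B_0$ has a $\Q$-simple factor of codimension $s\leq\sqrt p$, then that factor has rank zero and $r_0\leq s$. In that case, a point of order $p$ in degree $d$ satisfies $p\ll d\,(s+1)^2\log^2(s+2)$.
\end{remark}

\section{Heights of divisors of small degree}\label{sec:heights}
In this section, we prove Theorems \ref{thm:nef} and \ref{thm:height}.

We first recall a standard relation. A theta divisor has degree $g$ on $X$, and on $X^2$ we have $\theta\equiv(g+1)\xi-\Delta_{12}$. By the theorem of the cube, it follows that
\begin{equation}\label{eq:theta}
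\theta\equiv(g+d-1)\,\xi-\sum_{i<k}\Delta_{ik}\quad\text{on }X^d
\end{equation}
in any characteristic (cf. \cite[Ch. VIII, Sec. 5]{ACGH}).

\subsection{Curves over finite fields}
\begin{proof}[Proof of Theorem \ref{thm:nef}]
Since $R>q+1$, we have $g\geq1$. We work over $\ov\F_q$. Let $\pi:X\to X$ be the $q$-power Frobenius endomorphism, and let $B$ be a smooth projective connected curve.

For a morphism $y:B\to X$, let $n(y)$ be its degree, which is $0$ if $y$ is constant. Let $\Gamma_y\subset B\times X$ be its graph. On the free abelian group on these morphisms, we define a symmetric bilinear form by
\[
\br{y,y'}:=n(y)+n(y')-\Gamma_y\cdot\Gamma_{y'}.
\]
It is positive semi-definite by the Hodge index theorem \cite[Ch. V, Ex. 1.9]{Har}. The number $\Gamma_y\cdot\Gamma_{y'}$ is the degree of the pull-back of the diagonal under $(y,y'):B\to X^2$. Hence we have:
\begin{enumerate}
\item $\br{y,y}=2g\,n(y)$;
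\item $\br{y,y'}\leq n(y)+n(y')$ if $y\neq y'$;
\item $\br{y,\pi^ky}\leq n(y)+n(\pi^ky)-R\,n(y)$ for every $k\geq1$.
\end{enumerate}
Here (3) holds because the graph of $\pi^k$ meets the diagonal in $\#X(\F_{q^k})\geq R$ points.

Let $(y_1,\dots,y_d):B\to X^d$ be a non-constant morphism. Put $D:=\sum[y_i]$ and $n:=\sum n(y_i)$. The degree of $\xi$ on $B$ is $n$. By (\ref{eq:theta}), the degree of $\theta$ on $B$ is $\frac12\br{D,D}$. So we must prove that
\begin{equation}\label{eq:goal}
\br{D,D}\geq\frac{(R-(q+1)d)^2}{2q(g+d-1)}\cdot n.
\end{equation}
Constant morphisms lie in the kernel of the form, so we remove them from $D$. Then $D=\sum_{y\in S}m_y[y]$, where $S$ is a set of non-constant morphisms, $m_y\geq1$ and $\sum m_y\leq d$. We define
\[
S':=\{x\in S:\pi x\notin S\},\qquad D':=\sum_{x\in S'}[\pi x],\qquad n':=\sum_{x\in S'}n(x).
\]
Then $\#S'\leq d$ and $n'\leq n$. Also, $n(\pi x)=q\,n(x)$.

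First, we bound $\br{D',D'}$. Since $\pi$ is injective on points, the morphisms $\pi x$ for $x\in S'$ are distinct. By (1) and (2),
\[
\br{D',D'}\leq2gqn'+2(d-1)qn'\leq2q(g+d-1)\,n.
\]

Next, we bound $\br{D,D'}$. The supports of $D$ and $D'$ are disjoint, so (2) applies to every term. Let $y\in S$. The morphisms $y,\pi y,\pi^2y,\dots$ have distinct degrees, so there is a smallest $k\geq1$ with $\pi^ky\notin S$. Then $\pi^{k-1}y\in S'$, and so $\pi^ky$ occurs in $D'$. For this term we use (3) in place of (2). We obtain
\[
\br{D,D'}\leq\#S'\cdot n+dqn'-Rn\leq-(R-(q+1)d)\,n<0.
\]

Now (\ref{eq:goal}) follows from the Cauchy--Schwarz inequality $\br{D,D'}^2\leq\br{D,D}\br{D',D'}$.
\end{proof}

\subsection{Modular curves}
\begin{proof}[Proof of Theorem \ref{thm:height}]
Let $g$ be the genus of $X=X_\Gamma$, and put $m:=\mu/12$. By the genus formula, $g-1\leq m$. Since $\ell\nmid N$, the curve $X$ has a smooth projective model over the Witt vectors of $\ov\F_\ell$ \cite{KM}. Its special fibre has a model over $\F_{\ell^2}$ on which all supersingular points are rational, and there are at least $(\ell-1)m$ of them; see \cite{Ogg} for $X_0(N)$ and \cite[Sec. 3]{Poo} in general.

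We apply Theorem \ref{thm:nef} with $q=\ell^2$. From $d\leq m/(5\ell)$, we get
\[
R-(q+1)d\geq(\ell-1)m-\frac{\ell m}4\geq\frac{\ell m}4\quad\text{and}\quad g+d-1\leq\frac{11m}{10}.
\]
So the coefficient of $\xi$ in that theorem is at least $5m/352=5\mu/4224$. Thus $\theta-\frac{5\mu}{4224}\xi$ is nef on the special fibre of $X^d$. By (\ref{eq:theta}), this class is defined by a divisor on the whole model. A curve in the generic fibre specializes to an effective cycle with the same intersection numbers, so the class is also nef over $\ov\Q$.

Let $L$ be the sum of the pull-backs of $j^*\mathcal O(1)$ under the $d$ projections. Then $L\equiv\mu\xi$, and $\sum h(j(x_i))$ is a height attached to $L$. Since $\frac1{850}<\frac5{4224}$ and $\xi$ is ample, the class $\theta-\frac1{850}L$ is ample. A height attached to an ample class is bounded below. This proves the lower bound.

For the upper bound, (\ref{eq:theta}) gives
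\[
\tfrac1{10}L-\theta-\sum_{i<k}\Delta_{ik}\equiv\left(\tfrac{\mu}{10}-(g+d-1)\right)\xi.
\]
This class is ample because $g+d-1\leq11\mu/120$. A height attached to $\Delta_{ik}$ is bounded below outside $\Delta_{ik}$, and the upper bound follows. Only finitely many values of $d$ occur, so the constant can be chosen to depend only on $\Gamma$.
\end{proof}

\subsection{General curves}
The classes $\theta$ and $\xi$ come from the symmetric power of $X$, and ampleness may be tested there or on $X^d$. The class $\theta-t\xi$ is not nef for $t>g$, as one sees by letting a single coordinate vary. For a very general curve, the largest admissible $t$ has been studied by Kouvidakis \cite{Kou}, notably for $d=2$, and by Pacienza \cite{Pac} for $d=g/2$. The following shows that it has the order of $g$ in a range of $d$ that is linear in $g$.

\begin{corollary}\label{cor:general}
There is an absolute constant $c>0$ such that $\theta-cg\,\xi$ is ample on $X^d$ whenever $X$ is a general complex curve of genus $g\geq2$ and $1\leq d\leq cg$.
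\end{corollary}
\begin{proof}
By \cite{EHKPWZ}, there is a constant $0<c_0\leq1$ such that for every $g$ some curve of genus $g$ over $\F_2$ has at least $c_0g$ rational points. For such a curve and $d\leq c_0g/6$, the coefficient in Theorem \ref{thm:nef} is at least $c_0^2g/64$. So the assertion holds for this curve with $c=c_0^2/65$. Curves lift to characteristic $0$, ampleness is an open condition in families, and the moduli space of curves of genus $g$ is irreducible. This completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Abr} D. Abramovich, \emph{A linear lower bound on the gonality of modular curves}, Internat. Math. Res. Notices (1996), 1005--1011.
\bibitem{ACGH} E. Arbarello, M. Cornalba, P. Griffiths and J. Harris, \emph{Geometry of algebraic curves, Vol. I}, Springer, 1985.
\bibitem{CCS} P. L. Clark, B. Cook and J. Stankewicz, \emph{Torsion points on elliptic curves with complex multiplication}, Int. J. Number Theory \textbf{9} (2013), 447--479.
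\bibitem{DKSS} M. Derickx, S. Kamienny, W. Stein and M. Stoll, \emph{Torsion points on elliptic curves over number fields of small degree}, Algebra Number Theory \textbf{17} (2023), 267--308.
\bibitem{DS} M. Derickx and M. Stoll, \emph{Prime order torsion on elliptic curves over number fields. Part I: Asymptotics}, preprint, 2025.
\bibitem{DiSh} F. Diamond and J. Shurman, \emph{A first course in modular forms}, Springer, 2005.
\bibitem{EHKPWZ} N. Elkies, E. Howe, A. Kresch, B. Poonen, J. Wetherell and M. Zieve, \emph{Curves of every genus with many points, II: Asymptotically good families}, Duke Math. J. \textbf{122} (2004), 399--422.
\bibitem{Far} L. Fargues, \emph{La filtration de Harder--Narasimhan des sch\'emas en groupes finis et plats}, J. Reine Angew. Math. \textbf{645} (2010), 1--39.
\bibitem{Har} R. Hartshorne, \emph{Algebraic geometry}, Springer, 1977.
\bibitem{IS} H. Iwaniec and P. Sarnak, \emph{The non-vanishing of central values of automorphic $L$-functions and Landau--Siegel zeros}, Israel J. Math. \textbf{120} (2000), 155--177.
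\bibitem{Kato} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque \textbf{295} (2004), 117--290.
\bibitem{Katz} N. Katz, \emph{Galois properties of torsion points on abelian varieties}, Invent. Math. \textbf{62} (1981), 481--502.
\bibitem{KM} N. Katz and B. Mazur, \emph{Arithmetic moduli of elliptic curves}, Princeton University Press, 1985.
\bibitem{Koh} D. Kohel, \emph{Endomorphism rings of elliptic curves over finite fields}, Ph.D. thesis, University of California, Berkeley, 1996.
\bibitem{KL} V. Kolyvagin and D. Logachev, \emph{Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties}, Leningrad Math. J. \textbf{1} (1990), 1229--1253.
\bibitem{Kou} A. Kouvidakis, \emph{Divisors on symmetric products of curves}, Trans. Amer. Math. Soc. \textbf{337} (1993), 117--128.
\bibitem{LR} \'A. Lozano-Robledo, \emph{Uniform boundedness in terms of ramification}, Res. Number Theory \textbf{4} (2018), Paper No. 6.
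\bibitem{Maz77} B. Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES \textbf{47} (1977), 33--186.
\bibitem{Mer96} L. Merel, \emph{Bornes pour la torsion des courbes elliptiques sur les corps de nombres}, Invent. Math. \textbf{124} (1996), 437--449.
\bibitem{Mum} D. Mumford, \emph{A remark on Mordell's conjecture}, Amer. J. Math. \textbf{87} (1965), 1007--1016.
\bibitem{NNWZZ} F. Najman, P. Nie, J. Wei, W. Zhu and K. Zou, \emph{Rational torsion of modular Jacobians}, arXiv:2612.16634.
\bibitem{Ogg} A. Ogg, \emph{Hyperelliptic modular curves}, Bull. Soc. Math. France \textbf{102} (1974), 449--462.
\bibitem{Pac} G. Pacienza, \emph{On the nef cone of symmetric products of a generic curve}, Amer. J. Math. \textbf{125} (2003), 1117--1135.
\bibitem{Poo} B. Poonen, \emph{Gonality of modular curves in characteristic $p$}, Math. Res. Lett. \textbf{14} (2007), 691--701.
\bibitem{Yap} J. W. Yap, \emph{A new proof of Merel's uniform boundedness theorem}, arXiv:2611.39721.
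\bibitem{Yoo} H. Yoo, \emph{The rational cuspidal divisor class group of $X_0(N)$}, arXiv:1908.06411.
\end{thebibliography}

\end{document}
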